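\documentclass[final,onefignum,onetabnum]{siamart190516}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{algorithm,algorithmic}
\numberwithin{theorem}{section}
\newsiamremark{assumption}{Assumption}
\newsiamremark{remark}{Remark}

\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\polylog}{polylog}

\title{Linear Convergence in Polylogarithmic Parallel Time of a Domain Decomposition Method for Dual Total Variation Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We propose a multilevel domain decomposition method for the two-dimensional Rudin--Osher--Fatemi model in its box-constrained dual discretization.
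For every image, mesh, and regularization parameter, the error after $n$ iterations is at most an explicit multiple of $2^{-n}$.
On an image with $N$ pixels, one iteration takes $N \polylog N$ operations and $\polylog N$ parallel time with high probability.
The subdomains are built from the current iterate.
They admit a decomposition that is stable in $\ell^1$ with constant $O(\log N)$ and has no lower-order term, so the threshold of pseudo-linear convergence disappears.
The same method computes an exact maximum flow with arbitrarily many sources and sinks in a directed planar network with polynomially bounded integer capacities, in near-linear work and polylogarithmic parallel time.
Earlier algorithms for that problem attain one of these two bounds but not both.
\end{abstract}

\section{Introduction}
\label{Sec:Introduction}
The subject of this paper is the parallel solution of total variation minimization by domain decomposition methods~(DDMs).
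Let $\Omega \subset \mathbb{R}^2$ be a rectangle made of $N$ square pixels of side $h$, and let $X_h$ be the space of functions that are constant on each pixel.
For $f \in X_h$ and $\lambda > 0$, the discrete Rudin--Osher--Fatemi~(ROF) model~\cite{ROF} is
\begin{equation}
\label{ROF}
\min_{u \in X_h} \left\{ \frac{\lambda}{2} \| u - f \|^2 + TV_{\Omega}(u) \right\},
\end{equation}
where $\| \cdot \|$ is the $L^2(\Omega)$-norm.
Its dual problem is
\begin{equation}
\label{dual_ROF}
\min_{\p \in C} \left\{ \F(\p) := \frac{1}{2\lambda} \| \div \p + \lambda f \|^2 \right\}.
\end{equation}
Here $C$ consists of the lowest order Raviart--Thomas fields whose normal components vanish on the boundary of $\Omega$ and lie in $[-1,1]$ on the interior pixel edges~\cite{LPP,Park}.
Solutions of the two problems are related by $u^* = f + \lambda^{-1} \div \p^*$.

For elliptic problems, multilevel methods converge linearly, and each iteration needs nearly linear work and polylogarithmic parallel time.
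One would like to have such a method for~\eqref{ROF}.
Subspace corrections for the primal problem~\cite{FS} can stop at a wrong limit~\cite{LN}.
DDMs for the dual problem do converge~\cite{HL}, with energy error $O(1/n)$ after $n$ iterations~\cite{CTWY}, or $O(1/n^2)$ with acceleration~\cite{LPP,LP}.
Polyhedral arguments give linear convergence of related block methods, but at rates that deteriorate polynomially with the size of the problem~\cite{NJJ}.
Park~\cite{Park} obtained a size-independent rate for the overlapping additive Schwarz method, valid until the energy error reaches a threshold of order $|\Omega|/\delta^2$, where $\delta$ is the overlap.
The threshold in this \emph{pseudo-linear} convergence comes from the last term of the estimate
\begin{equation}
\label{old_stable}
\sum_k \| \div \mathbf{r}_k \|^2 \leq c_1 \| \div (\p - \q) \|^2 + c_2 \| \p - \q \|^2
\end{equation}
for a splitting $\p - \q = \sum_k \mathbf{r}_k$ into feasible local corrections.
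As noted in~\cite{Park}, the Helmholtz decomposition, which removes this term in unconstrained problems, does not seem to be available under the constraint.

A second approach gains one binary digit of $u^*$ at a time by computing maximum flows in the pixel graph~\cite{CD,Hochbaum}.
Every pixel may be a source or a sink.
This flow problem can be solved in near-linear time~\cite{BKMNW,Dong}, but those algorithms perform at least of the order of $\sqrt{N}$ steps one after another.
Miller and Naor~\cite{MN} gave parallel algorithms for the case where the amount sent or received by each vertex is prescribed, and for the case where the sources and sinks lie on few faces.
For prescribed amounts, or for one source and one sink, near-linear work with parallel time $N^{1/6} \polylog N$ is obtained in~\cite{KaS}.
Sankowski~\cite{Sankowski} solved the general case in polylogarithmic parallel time by algebraic methods, whose work is a large power of $N$.
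Table~\ref{Table:compare} summarizes the situation.

\begin{table} \centering
\caption{Methods for~\eqref{ROF} and~\eqref{dual_ROF} on $N$ pixels. The costs refer to one iteration.}
\resizebox{\textwidth}{!}{
\begin{tabular}{c|c|c|c}
method & convergence & work & parallel time \\ \hline
overlapping Schwarz~\cite{CTWY,Park} & $O(1/n)$, pseudo-linear & local solves & one local solve \\
accelerated DDMs~\cite{LPP,LP} & $O(1/n^2)$ & local solves & one local solve \\
flows computed by~\cite{BKMNW,Dong} & linear & $N \polylog N$ & $\sqrt{N}$ or more \\
flows computed by~\cite{Sankowski} & linear & $N^{O(1)}$ & $\polylog N$ \\
\textbf{this paper} & \textbf{linear} & $N \polylog N$ & $\polylog N$
\end{tabular}}
\label{Table:compare}
\end{table}

In this paper, we construct a DDM that has all three properties.
With no assumption on the data, its iterates satisfy
\begin{equation}
\label{main}
\| u^{(n)} - u^* \|_{L^{\infty}(\Omega)} \leq \frac{2^{-n}}{\lambda h}, \qquad
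\F(\p^{(n)}) - \F(\p^*) \leq \frac{|\Omega|}{2 \lambda h^2} \, 4^{-n},
\end{equation}
and each iteration takes $N \polylog N$ work and $\polylog N$ parallel time (Theorem~\ref{Thm:ROF}).
The outer iteration is a variant of the scaling schemes of~\cite{CD,Hochbaum,KoS}.
The new part is an additive Schwarz method for the flow problems, which solves the general planar maximum flow problem within the same bounds (Theorem~\ref{Thm:flow}).
To the best of our knowledge, these bounds were not known for either problem.

We depart from the framework of~\cite{Park} in two ways.
The stability of a decomposition is measured in $\ell^1$, and the subdomains are allowed to depend on the iterate.
The central result is Theorem~\ref{Thm:stable}: every directed planar network of degree at most four has a hierarchy of subdomains for which the $\ell^1$ analogue of~\eqref{old_stable} holds with $c_1 = O(\log N)$ and $c_2 = 0$.
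The interfaces are closed curves made of pieces of shortest dual paths.
A flow path can cross them in one direction only twice, unless it also crosses them in the other direction, and crossings in the other direction are absorbed by one-dimensional interface problems.

Several ingredients have earlier sources.
Separators made of shortest paths are due to Lipton and Tarjan~\cite{LT} and Thorup~\cite{Thorup}.
The local solver is built on~\cite{Hassin,MN}, and the inner iteration is the exponentiated gradient method~\cite{KW}.
Combining a coarse model of all flows with a first-order method follows Sherman~\cite{Sherman}, who treats undirected graphs.
Shortcutting directed flow paths through a hierarchy is used in the sequential algorithm of~\cite{BBLST}.
We rely on parallel shortest path algorithms from~\cite{FHLRS,KlS}, and these are the only randomized part of the method.

The result is one of complexity.
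The powers of $\log N$ are large, and we make no claim about practical performance.
It concerns the discretization~\eqref{dual_ROF} in two dimensions and does not cover discretizations with Euclidean ball constraints.

Section~\ref{Sec:General} introduces planar networks and the basic solvers.
Section~\ref{Sec:Schwarz} analyzes an abstract additive Schwarz method under a stability assumption, which is verified in Section~\ref{Sec:DD}.
Section~\ref{Sec:Applications} applies the method to~\eqref{ROF} and related problems, and Section~\ref{Sec:Conclusion} contains closing remarks.

\section{General setting}
\label{Sec:General}
We use the shared memory (PRAM) model.
\emph{Work} is the total number of operations, and \emph{depth} is the parallel time.
In Sections~\ref{Sec:General}--\ref{Sec:DD}, all integers have absolute value $N^{O(1)}$.
A computation on data of size $m \leq N^{O(1)}$ is called \emph{fast} if it takes $m \polylog N$ work and $\polylog N$ depth with probability at least $1 - N^{-s}$, for any fixed $s$.
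Fast computations remain fast when they are run in parallel on separate data or repeated $\polylog N$ times.
Sorting, prefix sums, list ranking, connected components, spanning trees, and subtree sums are fast~\cite{JaJa}.
Hence so is the construction of the faces and the dual of an embedded graph.

A \emph{network} $G$ is a connected graph embedded in the sphere, with vertex set $V$.
Each edge consists of two opposite arcs $a$ and $-a$, and each arc has an integer capacity $c(a) \geq 0$.
A \emph{flow} is a real function on the arcs with $r(-a) = -r(a)$.
It is \emph{feasible} if $r(a) \leq c(a)$ for all $a$.
Its divergence $\partial r(x)$ is the sum of $r(a)$ over the arcs leaving $x$.
We set
\begin{equation*}
\B(G) = \{ \partial r : r \text{ is a feasible flow in } G \},
\end{equation*}
which is a convex polytope containing $0$.
For a feasible integer flow $r$, the \emph{residual network} $G_r$ has capacities $c - r$, and $\B(G_r) = \B(G) - \partial r$.
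Every flow $r$ is a sum of weighted simple paths and cycles along arcs with $r(a) > 0$.
The paths lead from $\{ \partial r > 0 \}$ to $\{ \partial r < 0 \}$ and have total weight $\| \partial r \|_1 / 2$.

For $S \subset V$, let $c(S)$ be the total capacity of the arcs leaving $S$, and let $z(S) = \sum_{x \in S} z(x)$ for $z \in \mathbb{R}^V$.
We call $S$ a \emph{bond} if $S$ and $V \setminus S$ both induce connected subgraphs.
By Gale's theorem~\cite{Gale},
\begin{equation}
\label{Gale}
z \in \B(G) \iff z(V) = 0 \text{ and } z(S) \leq c(S) \text{ for every bond } S.
\end{equation}
Bonds suffice because $c(S) - z(S)$ is additive over the components of $S$ and, when $z(V) = 0$, over the components of $V \setminus S$.

The vertices of the dual graph are the faces of $G$.
The dual arc $a^*$ crosses $a$ with the tail of $a$ on its left, and its length is $c(a)$.
The arcs leaving a bond $S$ are dual to a simple directed cycle of length $c(S)$.
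The flows with zero divergence are exactly those of the form
\begin{equation}
\label{potential}
r(a) = \phi(\text{head of } a^*) - \phi(\text{tail of } a^*)
\end{equation}
for a function $\phi$ on the faces.

We need the following consequence of known shortest path algorithms.

\begin{proposition}
\label{Prop:SP}
The following computations on an embedded planar digraph with integer lengths are fast.
\begin{enumerate}
\item[\rm (i)] For nonnegative lengths, find the distances from an extra source that is joined to an arbitrary set of vertices.
\item[\rm (ii)] For lengths of either sign, find the distances from a given vertex or detect a negative cycle.
\end{enumerate}
\end{proposition}
\begin{proof}
Klein and Subramanian~\cite{KlS} compute single-source distances for nonnegative integer lengths in polylogarithmic time on a linear number of processors.
Their theorem covers planar digraphs, and also every $m$-vertex digraph that is supplied with a decomposition tree by separators of size $O(\sqrt{m} \polylog m)$.
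The planar case gives breadth-first search trees, and these give such a decomposition tree for a planar graph by the construction of~\cite{LT}.
Adding the extra source to each separator proves~(i).

Fischer et al.~\cite{FHLRS} give a randomized reduction from arbitrary to nonnegative integer lengths, which loses polylogarithmic factors in work and depth.
Their algorithm, including the subroutines it takes from~\cite{ABC}, calls the nonnegative solver on reweighted and possibly reversed subgraphs of the input with an added source.
The one exception is the routine \textsc{FewNegSSSP}, which uses $\polylog N$ layers, each a subgraph of the input.
These layers can be processed in turn, with the distances found so far placed on the arcs from the source.
Thus all calls are of type~(i), which proves~(ii).

Lengths of size $N^{O(1)}$ cost a factor $O(\log N)$ by scaling.
The output can be checked, so $O(\log N)$ repetitions give the required probability also on small graphs.
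\end{proof}

A shortest path tree can be read off from the distances for the lengths $mc(a) + 1$, where $m$ exceeds the number of dual vertices.
The next lemma is due to Miller and Naor~\cite{MN}.

\begin{lemma}
\label{Lem:route}
Given an integer vector $z$, it is fast to decide whether $z \in \B(G)$ and, if so, to find a feasible integer flow with divergence $z$.
It is also fast to find an integer maximum flow between two vertices.
\end{lemma}
\begin{proof}
If $z(V) = 0$, let $r_0$ be the flow on a spanning tree with $\partial r_0 = z$.
By~\eqref{potential}, $z \in \B(G)$ exactly when the dual graph with lengths $c - r_0$ has no negative cycle.
In that case, take for $\phi$ the distances from one face and add~\eqref{potential} to $r_0$.
The second claim follows by bisection on the value of the flow.
\end{proof}

The problem to be solved by the Schwarz method is the following.
Given $b \in \Z^V$, find a feasible integer flow $r$ and a set $S \subset V$ such that
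\begin{subequations}
\label{flow}
\begin{align}
&\partial r(x) \text{ lies between } 0 \text{ and } b(x) \text{ for every } x \in V, \label{flow1} \\
&b - \partial r \geq 0 \text{ on } S, \qquad b - \partial r \leq 0 \text{ on } V \setminus S, \label{flow2} \\
&r(a) = c(a) \text{ for every arc } a \text{ leaving } S. \label{flow3}
\end{align}
\end{subequations}
This is the maximum flow problem with supplies $b^+$ and demands $b^-$.
The \emph{value} of a feasible flow satisfying~\eqref{flow1} is $\| \partial r \|_1 / 2$.
If the value is maximal, then~\eqref{flow} holds with $S$ the set reachable from $\{ b > \partial r \}$ along arcs with $r(a) < c(a)$.
This set is found by Proposition~\ref{Prop:SP}(i).

Let $(r, S)$ solve~\eqref{flow}, and let $g = 1$ on $S$ and $g = -1$ elsewhere.
For $y \in \B(G)$ we have $\langle g, y \rangle = 2y(S) \leq 2c(S) = \langle g, \partial r \rangle$.
Therefore
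\begin{equation}
\label{subgradient}
\| b' - y \|_1 \geq \langle g, b' - y \rangle \geq \| b - \partial r \|_1 + \langle g, b' - b \rangle
\quad \forall b' \in \mathbb{R}^V, \ y \in \B(G).
\end{equation}
So $\partial r$ is a point of $\B(G)$ nearest to $b$ in $\ell^1$, and $g$ is a subgradient at $b$ of the distance to $\B(G)$.

The local problems of our method have data on a few faces only.
This case was also treated in~\cite{MN}, and we include a short proof of the form that we need.

\begin{lemma}
\label{Lem:local}
If $b$ is supported on the boundaries of $O(\log N)$ given faces, then solving~\eqref{flow} is fast.
\end{lemma}
\begin{proof}
Assign each vertex of the support to one corner of one of these faces.
Number the vertices assigned to a face by $0, 1, 2, \dots$ in the order of their corners.
We maintain a feasible integer flow $r$ satisfying~\eqref{flow1}, starting from $r = 0$.
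Let $b' = b - \partial r$, and let $\nu$ be the amount by which the value of $r$ falls short of the maximum.

A maximum flow for $b'$ in $G_r$ has value $\nu$.
Sort its paths into classes.
If the ends of a path are assigned to different faces, its class is the ordered pair of those faces.
Otherwise its class records the face, the highest binary digit $i$ in which the numbers of the ends differ, and whether the number increases.
There are $O(\log^2 N)$ classes.
For each class we compute a feasible integer flow in $G_r$ that satisfies~\eqref{flow1} for $b'$ and whose value is at least the weight of the class.
Adding the best of them to $r$ multiplies $\nu$ by at most $1 - 1/O(\log^2 N)$.
After $O(\log^3 N)$ repetitions, the integer $\nu$ is zero.

All arcs added below have reverse capacity zero.
For a pair of faces, put a source in the first and a sink in the second.
Join the source to the vertices of its face with $b' > 0$, and the vertices of the second face with $b' < 0$ to the sink, with capacities $|b'|$.
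The network stays planar, and Lemma~\ref{Lem:route} applies.

For a class with one face, suppose that the number increases; the other case is symmetric.
Split the numbers into consecutive blocks of length $2^{i+1}$.
Each path of the class leads from the first half of a block to the second half of the same block.
Discard the blocks that have no supply in the first half or no demand in the second.
For each remaining block $I$, put vertices $s_I$ and $t_I$ in the face.
Join $s_I$ to the supplies of the first half, and the demands of the second half to $t_I$, with capacities $|b'|$.
Add a return arc from $t_I$ to $s_I$ of capacity $\| b' \|_1$.

The blocks occupy disjoint parts of the boundary.
Hence the drawing is planar, and all return arcs have a common face $q$ on the same side.
Suppose that their dual arcs lead from $q$ to faces $q_I$.
By~\eqref{potential}, a feasible flow with zero divergence carries at most $\dist(q, q_I)$ on the return arc of $I$.
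The choice $\phi = \dist(q, \cdot)$ is feasible and attains all these bounds at once.
If the dual arcs point to $q$, use $\phi = -\dist(\cdot, q)$ instead.
The paths of the class, closed by the return arcs, form a competing flow.
So the restriction of our flow to $G_r$ has at least the required value.
\end{proof}

We will solve~\eqref{flow} by minimizing over $\B(G)$ the energy
\begin{equation*}
\Phi(d) = 2 \| b - d \|_1 + \| d \|_1 .
\end{equation*}
It is a sum of convex piecewise linear functions of the coordinates, with integer breakpoints and integer slopes in $[-3, 3]$.
Let $\Phi^*$ be its minimum over $\B(G)$.
The section ends with two lemmas on this energy.

\begin{lemma}
\label{Lem:sharp}
The minimum $\Phi^*$ is an integer, and every feasible flow $r$ with $\Phi(\partial r) = \Phi^*$ is a maximum flow for $b$.
For each $d \in \B(G)$, there is a minimizer $d^*$ such that
\begin{equation}
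\label{sharp}
\| d^* - d \|_1 \leq 2 \left( \Phi(d) - \Phi^* \right).
\end{equation}
\end{lemma}
\begin{proof}
The divergence of a solution of~\eqref{flow} minimizes $\| b - d \|_1$ by~\eqref{subgradient}.
It also minimizes $\| b - d \|_1 + \| d \|_1$, which is at least $\| b \|_1$, with equality exactly when $d$ lies between $0$ and $b$.
Since $\Phi$ is the sum of these two functions, the first two claims follow.

Let $d^*$ be a minimizer nearest to $d$ in $\ell^1$.
Take feasible flows $r, r^*$ with divergences $d, d^*$, and decompose $r^* - r$ into paths and cycles.
Subtracting a small multiple of one path from $r^*$ keeps the flow feasible and brings its divergence closer to $d$.
Hence $\Phi$ increases at a positive rate, and this rate is an integer.
Because $\Phi$ is separable, its derivative at $d^*$ in the direction $d - d^*$ is the weighted sum of these rates.
That sum is at least $\| d^* - d \|_1 / 2$, and convexity gives~\eqref{sharp}.
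\end{proof}

\begin{lemma}
\label{Lem:round}
Given a feasible flow $r$ with values in $2^{-j} \Z$, where $j = O(\log N)$, it is fast to find a feasible integer flow $r'$ with $\Phi(\partial r') \leq \Phi(\partial r)$.
\end{lemma}
\begin{proof}
We use the standard rounding along closed trails; see~\cite{Cohen}.
Add a vertex that sends $\partial r(x)$ to each $x$ along a new edge, so that the divergence becomes zero.
The edges carrying an odd multiple of $2^{-j}$ form a subgraph with even degrees.
Pair them at each vertex to obtain edge-disjoint closed trails.
Sending $\pm 2^{-j}$ around a trail keeps each value between the same two consecutive integers.
So feasibility is preserved, $\Phi$ changes linearly, and one of the two signs does not increase $\Phi$.
Doing this on all trails lowers $j$ by one.
\end{proof}

\section{An additive Schwarz method}
\label{Sec:Schwarz}
A \emph{local network} for $G$ is a network $P_k$ with a set of \emph{terminals}, each of which is mapped to a vertex of $G$.
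Let $\D_k$ be the set of vectors in $\B(P_k)$ that are supported on the terminals.
We regard $z = (z_k)_k$, where $z_k$ is a vector on the terminals of $P_k$, as an element of $\mathbb{R}^M$.
The extension operator $E \colon \mathbb{R}^M \to \mathbb{R}^V$ adds each entry to the corresponding vertex of $G$.
Note that $\| Ez \|_1 \leq \| z \|_1$.
We write $\D = \prod_k \D_k$.

\begin{assumption}
\label{Ass:stable}
There are constants $K_0, K_1 \geq 1$ such that $G$, and each of its residual networks, has a family of local networks with the following properties.
Here $\B$ denotes the polytope of the network in question.
\begin{enumerate}
\item[\rm (i)] $Ez \in K_0 \B$ for every $z \in \D$.
\item[\rm (ii)] Every $d \in \B$ can be written as $d = Ez$ with $z \in \D$ and $\| z \|_1 \leq K_1 \| d \|_1$.
\end{enumerate}
\end{assumption}

The constant $K_0$ plays the role of the number of colors in a Schwarz method.
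Condition~(ii) replaces~\eqref{old_stable}, and only the divergence appears on its right-hand side.

Let $\tau$ be the power of two in $(1/(2K_0), 1/K_0]$, and put
\begin{equation*}
\omega = \frac{1}{288 K_1}, \qquad
T = \left\lceil \frac{16 K_1 \log 2M}{\omega} \right\rceil, \qquad
\Psi(\theta) = \log \sum_{i=1}^{M} \left( e^{\theta_i} + e^{-\theta_i} \right).
\end{equation*}
The method is stated as Algorithm~\ref{Alg:ASM}.
Its inner loop adjusts the data of the local problems until the local corrections nearly match at the interfaces.

\begin{algorithm}[t]
\caption{Additive Schwarz method for the flow problem~\eqref{flow}}
\label{Alg:ASM}
\begin{algorithmic}
\STATE Set $r = 0$ and $\Delta = 2 \| b \|_1$.
\WHILE{$\Delta \geq 1$}
\STATE Build the local networks for $G_r$. Set $d = \partial r$, $R = 2 K_1 \Delta$, and $\theta^0 = 0$.
\FOR{$t = 0, \dots, T-1$}
\STATE Choose $z^t$ with dyadic denominator $O(M)$ and $\| z^t - R \nabla \Psi(\theta^t) \|_1 \leq 1/24$.
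\STATE For all $k$ in parallel, find a point $y_k^t \in \D_k$ nearest to $z_k^t$ in $\ell^1$, and a subgradient $g_k^t$ of the $\ell^1$-distance to $\D_k$ at $z_k^t$.
\STATE Take a subgradient $\xi^t$ of $\Phi$ at $d + Ez^t$, and set $\theta^{t+1} = \theta^t - \omega (E^* \xi^t + 3 g^t)$.
\ENDFOR
\STATE Let $y$ be the vector $y^t$ with the least $\Phi(d + Ey^t)$.
\STATE Add to $r$ a feasible flow in $G_r$ with divergence $\tau E y$, and round $r$ by Lemma~\ref{Lem:round}.
\STATE Set $\Delta \leftarrow \lfloor (1 - \tau/2) \Delta \rfloor$.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

The local step is problem~\eqref{flow} on $P_k$ with datum $z_k^t$, after the denominator has been cleared.
Indeed, by~\eqref{flow1} the resulting divergence is supported on the terminals, and~\eqref{subgradient} supplies $y_k^t$ and $g_k^t$.
The flow with divergence $\tau E y$ exists by Assumption~\ref{Ass:stable}(i), and it is found by Lemma~\ref{Lem:route}.
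The analysis rests on the following descent estimate.

\begin{lemma}
\label{Lem:descent}
If $\Phi(d) - \Phi^* \leq \Delta$ at the start of a pass of the outer loop, then $\Phi(d + Ey) - \Phi^* \leq \Delta/2$.
\end{lemma}
\begin{proof}
Consider the convex function
\begin{equation*}
\Lambda(z) = \Phi(d + Ez) + 3 \min_{y' \in \D} \| z - y' \|_1 .
\end{equation*}
Since $\Phi$ is $3$-Lipschitz in $\ell^1$, we have $\Phi(d + Ey^t) \leq \Lambda(z^t)$.
The vector $\zeta^t = E^* \xi^t + 3g^t$ is a subgradient of $\Lambda$ at $z^t$, and $\| \zeta^t \|_{\infty} \leq 6$.
Take $d^*$ from Lemma~\ref{Lem:sharp}, so that $d^* - d \in \B(G_r)$.
Assumption~\ref{Ass:stable}(ii) gives $z^* \in \D$ with $Ez^* = d^* - d$ and $\| z^* \|_1 \leq R$.
In particular, $\Lambda(z^*) = \Phi^*$.

The second derivative of $\Psi$ in a direction $\zeta$ is the variance of a random variable with values $\pm \zeta_i$.
Hence
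\begin{equation*}
\Psi(\theta^{t+1}) \leq \Psi(\theta^t) - \omega \langle \zeta^t, \nabla \Psi(\theta^t) \rangle + 18 \omega^2 .
\end{equation*}
We sum over $t$ and use $\Psi(0) = \log 2M$ and $\Psi(\theta^T) \geq \| \theta^T \|_{\infty} \geq \langle \theta^T, z^* \rangle / R$.
This gives
\begin{equation*}
\frac{1}{T} \sum_{t=0}^{T-1} \langle \zeta^t, R \nabla \Psi(\theta^t) - z^* \rangle
\leq \frac{R \log 2M}{\omega T} + 18 \omega R \leq \frac{\Delta}{4}.
\end{equation*}
Replacing $R \nabla \Psi(\theta^t)$ by $z^t$ adds at most $6/24 \leq \Delta/4$.
The claim now follows from $\Lambda(z^t) - \Phi^* \leq \langle \zeta^t, z^t - z^* \rangle$.
\end{proof}

\begin{theorem}
\label{Thm:rate}
Under Assumption~\ref{Ass:stable}, the flow after $n$ passes of the outer loop of Algorithm~\ref{Alg:ASM} satisfies
\begin{equation*}
\Phi(\partial r) - \Phi^* \leq 2 \| b \|_1 \left( 1 - \frac{1}{4K_0} \right)^n .
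\end{equation*}
The algorithm stops with an exact maximum flow after $O(K_0 \log (2 + \| b \|_1))$ passes.
Each pass consists of $O(K_1^2 \log 2M)$ rounds of parallel local solves.
\end{theorem}
\begin{proof}
We show that $\Phi(\partial r) - \Phi^* \leq \Delta$ holds throughout.
It holds at the start, as $\Phi(0) = 2 \| b \|_1$ and $\Phi^* \geq 0$.
By convexity and Lemma~\ref{Lem:descent},
\begin{equation*}
\Phi(d + \tau E y) - \Phi^* \leq (1 - \tau) \Delta + \tau \Delta / 2 = (1 - \tau/2) \Delta .
\end{equation*}
Rounding does not increase the energy, and it makes the energy error an integer.
So the bound holds for the new $\Delta$.
When $\Delta = 0$, the flow is maximal by Lemma~\ref{Lem:sharp}.
\end{proof}

\section{Domain decomposition}
\label{Sec:DD}
Let $G$ be a network with $N \geq 2$ vertices, all of degree at most four.
We construct local networks of three kinds: subdomains, interface networks, and single edges.
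The construction works for arbitrary capacities, so it applies to every residual network.

\subsection{Subdomains}
The only subdomain of level $0$ is $G$.
A subdomain $P$ with $m \geq 2$ vertices is split into \emph{children}, which form the next level, by the following three steps.
All faces and dual arcs refer to $P$ as an embedded graph in its own right.

\emph{Step 1: a closed dual walk.}
Take a shortest path tree in the dual graph, directed away from an arbitrary face $q_0$.
The edges of $P$ that are not dual to this tree form a spanning tree of $P$.
A centroid of the spanning tree has a branch with between $(m-1)/4$ and $m/2$ vertices.
So there is an edge $e$ whose removal splits the spanning tree into two parts of at most $7m/8$ vertices each.
Let $a_0$ be an arc of $e$, and let $a_0^*$ lead from $v_1$ to $v_2$.
Let $Q_1$ and $Q_2$ be the tree paths from $q_0$ to $v_1$ and $v_2$, and let $Q_3$ be a simple shortest path from $v_2$ to $q_0$.
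Define the closed directed walk
\begin{equation*}
W = Q_1 \, a_0^* \, Q_3 \, Q_2 \, Q_3 .
\end{equation*}
Every edge between the two parts is dual to an edge of $W$, because these edges are dual to the fundamental cycle of $a_0^*$.

\emph{Step 2: disjoint circles.}
Each time $W$ uses a dual arc $a^*$, mark a new point on the edge of $a$, with the direction of $a^*$.
Since $W$ is closed, each face has as many marks pointing in as pointing out.
Join inward marks to outward marks by disjoint chords of the face, by repeatedly pairing two consecutive marks of opposite types.
This is Seifert's smoothing of $W$.
The chords form disjoint oriented simple closed curves, which we call \emph{circles}.
By the orientation of dual arcs,
\begin{equation}
\label{direction}
\text{an arc $a$ crosses a circle from left to right only if $W$ uses $a^*$.}
\end{equation}

\emph{Step 3: core and petals.}
The circles divide the sphere into regions, and adjacency of regions defines a tree.
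Weight each region by its number of vertices, and call a centroid region the \emph{core}.
Each circle on the boundary of the core bounds a disc on the side away from the core.
We call these discs \emph{petals}.
They are disjoint, and each contains at most $m/2$ vertices.
\emph{Delete} every edge that crosses the boundary of a petal.
The children of $P$ are the components of what remains.

A \emph{boundary vertex} of a subdomain is a vertex incident to an edge of $G$ that does not belong to the subdomain.
An arc $a$ of $P$ is \emph{special} if its edge is deleted and $W$ uses $a^*$.

\begin{lemma}
\label{Lem:split}
The splitting is fast and has the following properties.
\begin{enumerate}
\item[\rm (i)] Every child of $P$ has at most $7m/8$ vertices.
\item[\rm (ii)] The boundary vertices of a subdomain of level $j$ lie on at most $j$ of its faces.
\item[\rm (iii)] A directed path in $P$ without special arcs uses at most two deleted edges.
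\end{enumerate}
\end{lemma}
\begin{proof}
Step~1 needs two shortest path trees and subtree sums.
In Step~2, each face has $O(1)$ marks.
Step~3 needs connected components and subtree sums in a subdivision of size $O(m)$.
Hence the splitting is fast.

(i) Each child lies in a petal or in the core.
In the first case it has at most $m/2$ vertices.
In the second case its edges carry no marks, because the core contains no circle.
The child then lies in one of the two parts of Step~1.

(ii) We show by induction that the edges of $G$ that are incident to a subdomain of level $j$, but missing from it, lie in at most $j$ of its faces.
Let $P'$ be a child of $P$.
Each face of $P$ is contained in a face of $P'$.
So it suffices to show that the deleted edges incident to $P'$ lie in a single face of $P'$.
For this we need a connected set that is disjoint from $P'$ and meets all of these edges.
If $P'$ lies in a petal, the boundary of that petal is such a set.
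If $P'$ lies in the core, the walk $W$, drawn in the dual graph, is such a set.

(iii) By~\eqref{direction}, the path crosses petal boundaries only from right to left.
So each petal can either only be entered or only be left.
The path leaves a petal only if it starts there, and once it enters a petal it stays there.
It therefore crosses petal boundaries at most twice.
\end{proof}

By~(i), subdomains with more than one vertex occur only at the levels $0, \dots, L-1$, where
\begin{equation*}
L = \lceil \log_{8/7} N \rceil .
\end{equation*}
Each of them is a local network, with its boundary vertices as terminals.
The faces in~(ii) are identified by the corners where edges are missing.
Each edge of $G$ is also a local network, with its two ends as terminals.

\subsection{Interface networks}
Lemma~\ref{Lem:split}(iii) says nothing about paths that use special arcs.
To handle them, we show that the flows between points along a shortest dual path are described, up to a constant factor, by a one-dimensional network.

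Let $Q = (q_0, \dots, q_{\ell})$, with $\ell \geq 1$, be a simple shortest dual path in $P$.
Write $a_i^*$ for its arc from $q_{i-1}$ to $q_i$, and $x_i$ for the tail of $a_i$.
Put
\begin{equation*}
\mu_i = c(a_i), \qquad \rho(q) = \dist(q_0, q), \qquad s_i = \rho(q_i) = \mu_1 + \dots + \mu_i .
\end{equation*}
We will use repeatedly that $x_i$ and $x_{i+1}$ both lie on the face $q_i$.

For $1 \leq l < \ell$ and $w \in \{ 0, 1, 2, 4, 8, \dots \}$, define the \emph{band}
\begin{equation*}
J(l, 0) = \{ s_l \}, \qquad
J(l, w) = \left[ (\lfloor s_l / w \rfloor - 1) w, \ (\lfloor s_l / w \rfloor + 2) w \right] \quad (w \geq 1).
\end{equation*}
It has length $3w$ and contains $[s_l - w, s_l + w]$.
For such a band $J$, let $i \leq j$ be the first and last indices with $s_i, s_j \in J$.
Let $D_J$ be the component containing $q_i, \dots, q_j$ of the dual subgraph induced by $\{ q : \rho(q) \in J \}$.
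Call a vertex set $S$ \emph{admissible} if every edge between $S$ and its complement is dual to an edge of $D_J$.

Let $\sigma^+(J)$ be the least $c(S)$ over the admissible sets that contain all of $x_1, \dots, x_i$ and none of $x_{j+1}, \dots, x_{\ell}$.
Define $\sigma^-(J)$ in the same way, with the two lists exchanged.
The value is $0$ if one of the lists is empty, and $\infty$ if there is no such set.
Finally, set
\begin{equation}
\label{gamma}
\gamma_l^{\pm} = \min_w \left\{ \sigma^{\pm}(J(l, w)) + 3w \right\}.
\end{equation}

The \emph{interface network} $\Pi_Q$ is a tree.
It consists of a path of $\ell$ vertices, with capacity $\gamma_l^+$ from vertex $l$ to vertex $l+1$ and capacity $\gamma_l^-$ in the other direction.
A terminal is attached to vertex $i$ by an edge of capacity $\mu_i$ in both directions, and it is mapped to $x_i$.
With $Z_l = z_1 + \dots + z_l$, the set of divergences of this local network is
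\begin{equation*}
\D_Q = \left\{ z \in \mathbb{R}^{\ell} : |z_i| \leq \mu_i \text{ for all } i, \ Z_{\ell} = 0, \ -\gamma_l^- \leq Z_l \leq \gamma_l^+ \text{ for all } l < \ell \right\}.
\end{equation*}

\begin{lemma}
\label{Lem:interface}
The construction of $\Pi_Q$ is fast.
For $z \in \mathbb{R}^{\ell}$, let $\hat{z}$ be the vector on $P$ obtained by adding each $z_i$ at $x_i$.
\begin{enumerate}
\item[\rm (i)] If $|z_i| \leq \mu_i$ for all $i$ and $\hat{z} \in \B(P)$, then $z \in \D_Q$.
\item[\rm (ii)] If $z \in \D_Q$, then $\hat{z} \in 8 \B(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Admissible sets are the vertex sets of the graph obtained from $P$ by contracting all edges not dual to $D_J$.
That graph is the planar dual of $D_J$.
The faces $q_1, \dots, q_{i-1}$ are not in $D_J$, so the contraction merges $x_1, \dots, x_i$ into one vertex.
Likewise it merges $x_{j+1}, \dots, x_{\ell}$.
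Hence, outside the cases of value $0$ or $\infty$ noted above, $\sigma^{\pm}(J)$ is the value of a maximum flow between two vertices of a planar network, and Lemma~\ref{Lem:route} applies.
For fixed $w$, each face lies in at most four distinct bands, so the graphs $D_J$ have total size $O(m)$.
If $w \geq s_{\ell}$, then $i = 0$ and $\sigma^{\pm} = 0$.
Thus $\gamma_l^{\pm} \leq N^{O(1)}$, and only $O(\log N)$ values of $w$ matter in~\eqref{gamma}.
The construction is therefore fast.

(i) Clearly $Z_{\ell} = 0$.
Let $J = J(l, w)$, and let $S$ compete in the definition of $\sigma^+(J)$.
Since $i \leq l \leq j$, the sums $Z_l$ and $\hat{z}(S)$ differ only in terms with indices $i+1, \dots, j$.
So
\begin{equation*}
Z_l \leq \hat{z}(S) + (s_j - s_i) \leq c(S) + 3w .
\end{equation*}
This gives $Z_l \leq \gamma_l^+$.
The same argument, with $-Z_l = z_{l+1} + \dots + z_{\ell}$, gives $-Z_l \leq \gamma_l^-$.

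(ii) We check~\eqref{Gale}.
Let $S$ be a bond of $P$, and let $\Gamma$ be its directed dual cycle, of length $c(S)$.
If a face is not on $\Gamma$, all its vertices lie on the same side of the bond.
So if $\Gamma$ avoids $Q$, all $x_i$ lie on one side and $\hat{z}(S) = 0$.

Otherwise, let $q_l$ and $q_{l'}$ be the first and last vertices of $Q$ on $\Gamma$.
The cycle contains a directed path from $q_l$ to $q_{l'}$, and $Q$ is a shortest path.
Hence
\begin{equation}
\label{middle}
\sum_{l < i \leq l'} |z_i| \leq s_{l'} - s_l \leq c(S).
\end{equation}
The prefix $x_1, \dots, x_l$ lies on one side of the bond, and so does the suffix $x_{l'+1}, \dots, x_{\ell}$.
If prefix and suffix together lie on one side, then~\eqref{middle} and $Z_{\ell} = 0$ give $|\hat{z}(S)| \leq c(S)$.

It remains to consider a nonempty prefix and a nonempty suffix on different sides.
Suppose that $S$ contains the prefix.
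Let $w$ be the least element of $\{ 0, 1, 2, 4, \dots \}$ with $w \geq c(S)$, so that $w \leq 2c(S)$, and let $J = J(l, w)$.
Every face $q$ on $\Gamma$ can be reached from $q_l$ along $\Gamma$, and can reach $q_l$ along $\Gamma$.
Therefore $|\rho(q) - s_l| \leq w$, and $\Gamma$ lies in $D_J$.
The first and last indices of this band satisfy $i \leq l$ and $j \geq l'$.
So $S$ competes in the definition of $\sigma^+(J)$, and $\gamma_l^+ \leq c(S) + 3w \leq 7c(S)$.
By~\eqref{middle},
\begin{equation*}
\hat{z}(S) \leq Z_l + c(S) \leq 8 c(S).
\end{equation*}
If $S$ contains the suffix, the same reasoning gives $\hat{z}(S) \leq -Z_l + c(S) \leq \gamma_l^- + c(S) \leq 8c(S)$.
\end{proof}

For every subdomain that is split, we include the interface networks of the nontrivial paths among $Q_1$, $Q_2$, $Q_3$.
This completes the family of local networks.
Its total size is $O(N \log N)$.

\subsection{Stable decomposition}
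We can now verify the assumption of Section~\ref{Sec:Schwarz}.

\begin{theorem}
\label{Thm:stable}
For arbitrary capacities, the local networks above satisfy Assumption~\ref{Ass:stable} with $K_0 = 26L$ and $K_1 = 64L$.
\end{theorem}
\begin{proof}
We begin with condition~(i).
The subdomains of one level are disjoint, so together they contribute an element of $\B(G)$.
By Lemma~\ref{Lem:interface}(ii), the interface networks of one level contribute an element of $24 \B(G)$.
The single edges together contribute an element of $\B(G)$.
The total lies in $(25L + 1) \B(G) \subset 26L \, \B(G)$.

For condition~(ii), decompose a feasible flow with divergence $d$, and discard the cycles.
We obtain simple paths of total weight $\| d \|_1 / 2$, whose load on each arc is at most its capacity.
We cut each path $\pi$ into subpaths called \emph{hops}, and assign each hop to a local network.

This is done level by level.
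At each level, at most two subpaths of $\pi$ are \emph{active}.
Each active subpath lies in one subdomain and contains an end of $\pi$.
Any of its ends that is not an end of $\pi$ is a boundary vertex of that subdomain.
At level $0$, the whole path is active.

Let $\pi'$ be active in $P$, and follow it from its start.
Suppose that we meet a special arc whose dual lies on $Q_{\nu}$, for some $\nu \in \{ 1, 2, 3 \}$.
Find the last special arc of $\pi'$ whose dual lies on $Q_{\nu}$.
The subpath between the tails of these two arcs is a hop, assigned to $\Pi_{Q_{\nu}}$.
The last arc is a hop, assigned to its edge, and we continue from its head.
This happens at most once for each $\nu$.
The only other possible special arc is $a_0$.
If we meet it, we assign it to its edge.

These at most four events leave at most five stretches of $\pi'$ without special arcs.
By Lemma~\ref{Lem:split}(iii), each stretch uses at most two deleted edges, and we assign these to their edge networks.
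What remains of $\pi'$ is at most $15$ subpaths, each inside one child of $P$.
Those containing an end of $\pi$ are active at the next level.
Each of the others joins two boundary vertices of its child, and it becomes a hop assigned to that child.
Thus $\pi'$ produces at most $3 + 14 + 15 = 32$ hops.
An active subpath in a one-vertex subdomain has no arcs.
So $\pi$ is completely cut into at most $64L$ hops.

Give each hop the weight of its path.
Let the vector $z_k$ record, at each terminal of $P_k$, the weight of the hops assigned to $P_k$ that start there minus the weight of those that end there.
Then $Ez = d$ and
\begin{equation*}
\| z \|_1 \leq 2 \cdot 64 L \cdot \frac{\| d \|_1}{2} = 64 L \| d \|_1 .
\end{equation*}
The hops assigned to one local network are edge-disjoint parts of each original path, so they respect the capacities of $G$.
This proves $z_k \in \D_k$ for subdomains and edges.

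For an interface network $\Pi_Q$ of $P$, it proves $\hat{z}_k \in \B(P)$.
Moreover, a hop that starts or ends at terminal $i$ belongs to a path that uses $a_i$.
Each path has at most one hop starting there and at most one ending there.
The two total weights are therefore at most $\mu_i$, and so is the absolute value of their difference.
Lemma~\ref{Lem:interface}(i) now gives $z_k \in \D_Q$.
\end{proof}

\begin{remark}
\label{Rem:adaptive}
The dependence on the capacities is essential.
If the arcs of positive capacity form a single path that crosses a fixed interface many times, then corrections on the two sides must cut that path at every crossing.
The constant $K_1$ is then at least proportional to the number of crossings.
\end{remark}

Combining Theorems~\ref{Thm:rate} and~\ref{Thm:stable} yields our result on flows.

\begin{theorem}
\label{Thm:flow}
Let $G$ be an embedded simple planar graph with $N$ vertices.
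Let its arc capacities and the vector $b$ be integers of absolute value $N^{O(1)}$.
Then an integer maximum flow and a minimum cut, that is, a solution of~\eqref{flow}, can be computed with $N \polylog N$ work and $\polylog N$ depth, with high probability.
\end{theorem}
\begin{proof}
We may treat the components separately.
Replace each vertex of degree greater than four by a path of copies, one for each incident edge in cyclic order.
Join the copies with capacity $\| b \|_1 + 1$ in both directions, and place the value of $b$ on one copy.
This leaves the problem unchanged and gives a network of size $O(N)$ and degree at most four.

Run Algorithm~\ref{Alg:ASM}.
By Theorems~\ref{Thm:rate} and~\ref{Thm:stable}, it makes $O(\log^2 N)$ passes, each with $O(\log^3 N)$ rounds of local solves.
Building the local networks is fast by Lemmas~\ref{Lem:split} and~\ref{Lem:interface}.
They have total size $O(N \log N)$.
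The terminals of each lie on at most $L$ faces, by Lemma~\ref{Lem:split}(ii) and because a tree has one face.
So a round of local solves is fast by Lemma~\ref{Lem:local}.
The update of $r$ is fast by Lemmas~\ref{Lem:route} and~\ref{Lem:round}.
All residual capacities are $N^{O(1)}$, and all denominators are $N \polylog N$.
Finally, $\| \theta^t \|_{\infty} = O(\log^2 N)$, so $z^t$ can be evaluated to the required accuracy with $\polylog N$ operations per entry.
\end{proof}

Conditions~\eqref{flow} are easy to check.
By repeating the algorithm after a failure, we may assume that its output is always correct and that only its cost is random.

\section{Applications}
\label{Sec:Applications}
We first apply Theorem~\ref{Thm:flow} to the ROF model and then to some related problems.

\subsection{The Rudin--Osher--Fatemi model}
Let $G$ be the graph of pixels, in which two pixels are adjacent if they share a side.
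A Raviart--Thomas field $\p$ corresponds to the flow $p$ whose value on an arc is the normal component of $\p$ in the direction of that arc.
Then $\p \in C$ means $|p| \leq 1$, and $\div \p = h^{-1} \partial p$.
With $\hat{f} = \lambda h f$ and the Euclidean norm $| \cdot |_2$, we have
\begin{equation}
\label{scaled}
\F(\p) = \frac{1}{2\lambda} | \hat{f} + \partial p |_2^2, \qquad
v^* := \hat{f} + \partial p^* = \lambda h u^* .
\end{equation}
Say that $p$ is \emph{calibrated} to a function $v$ if $|p| \leq 1$ and $p(a) = 1$ for every arc $a = (x, y)$ with $v(y) > v(x)$.
The optimality condition for~\eqref{dual_ROF} states that $p^*$ is calibrated to $v^*$.

The state of the method consists of a scale $\eta = 2^{-n}$ and a pair $(v, p)$ with values in $\eta \Z$, such that $p$ is calibrated to $v$.
Its \emph{residual} is the integer vector
\begin{equation*}
b = \lfloor \hat{f} / \eta \rfloor + (\partial p - v) / \eta .
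\end{equation*}
A \emph{move} is the following operation.
Give the arc $a = (x, y)$ the capacity
\begin{equation*}
c(a) = \begin{cases}
\min \{ (1 + p(a)) / \eta, \ 8N \} & \text{if } v(x) = v(y), \\
0 & \text{otherwise.}
\end{cases}
\end{equation*}
Solve~\eqref{flow} for the residual $b$ by Theorem~\ref{Thm:flow}.
Then replace $p$ by $p - \eta r$, and add $\eta$ to $v$ on $S$.

\begin{lemma}
\label{Lem:move}
Suppose that $-1 \leq b \leq j$ with $1 \leq j \leq 7$.
After a move, $p$ is still calibrated to $v$, and $-1 \leq b \leq j - 1$.
\end{lemma}
\begin{proof}
The capacities ensure $p(a) - \eta r(a) \geq -1$ on every arc, so $|p| \leq 1$ is preserved.
Let $a = (x, y)$ be an arc with $v(y) > v(x)$ after the move.
The values of $v$ lie in $\eta \Z$, so $v(y) \geq v(x)$ held before the move.
If that inequality was strict, then $p(a) = 1$ and $r(a) = 0$.
Otherwise $y \in S$ and $x \notin S$, so $r(-a) = c(-a)$ by~\eqref{flow3}.
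Since $c(S) = \partial r(S) \leq 7N$, this capacity was not truncated at $8N$.
Hence the new value of $p(-a)$ is $-1$, as required.

The new residual is $b - \partial r - 1$ on $S$ and $b - \partial r$ elsewhere.
By~\eqref{flow1} and~\eqref{flow2}, we have $0 \leq b - \partial r \leq j$ on $S$ and $-1 \leq b - \partial r \leq 0$ elsewhere.
\end{proof}

\begin{algorithm}[t]
\caption{Domain decomposition method for~\eqref{ROF} and~\eqref{dual_ROF}}
\label{Alg:ROF}
\begin{algorithmic}
\STATE Set $\eta = 1$, $v = \lfloor \hat{f} \rfloor - 3$, and $p(a) = \sign (v(y) - v(x))$ for each arc $a = (x, y)$.
\STATE Perform seven moves.
\FOR{$n = 0, 1, 2, \dots$}
\STATE Output $u^{(n)} = v / (\lambda h)$ and the field $\p^{(n)}$ corresponding to $p$.
\STATE Set $\eta \leftarrow \eta / 2$, then $v \leftarrow v - \eta$, and perform two moves.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The complete method is Algorithm~\ref{Alg:ROF}.
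In its cost, an arithmetic or rounding operation on an entry of $\hat{f}$, $v$, or $p$ counts as one operation.
There are $O(N)$ of these per iteration.

\begin{theorem}
\label{Thm:ROF}
For every $f \in X_h$, $\lambda > 0$, $h > 0$, and $n \geq 0$, the iterates of Algorithm~\ref{Alg:ROF} satisfy $\p^{(n)} \in C$ and
\begin{equation*}
\| u^{(n)} - u^* \|_{L^{\infty}(\Omega)} \leq \frac{2^{-n}}{\lambda h}, \qquad
\F(\p^{(n)}) - \F(\p^*) \leq \frac{|\Omega|}{2 \lambda h^2} \, 4^{-n}.
\end{equation*}
With high probability, the initialization and each iteration take $N \polylog N$ work and $\polylog N$ depth.
These bounds do not depend on $f$, $\lambda$, $h$, or $n$.
\end{theorem}
\begin{proof}
Initially $b = \partial p + 3 \in [-1, 7]$.
By Lemma~\ref{Lem:move}, seven moves give $b \in \{ -1, 0 \}$.
Halving $\eta$ turns $b$ into $2b$ or $2b + 1$ at each pixel, and lowering $v$ by $\eta$ adds $1$.
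Then $b \in [-1, 2]$, and two moves restore $b \in \{ -1, 0 \}$.
All flow problems have integer data bounded by $8N$, so Theorem~\ref{Thm:flow} gives the cost.

At the $n$th output, $p$ is calibrated to $v$, and
\begin{equation*}
e := \hat{f} + \partial p - v = \eta b + \hat{f} - \eta \lfloor \hat{f} / \eta \rfloor
\end{equation*}
satisfies $|e| \leq \eta = 2^{-n}$ at every pixel.

Let $A = \{ v - v^* > \eta \}$, and let $a = (x, y)$ be an arc leaving $A$.
Then $v(x) - v(y) > v^*(x) - v^*(y)$.
So either $v(x) > v(y)$ and $p(a) = -1$, or $v^*(x) < v^*(y)$ and $p^*(a) = 1$.
In both cases $p(a) \leq p^*(a)$.
Summing the identity $v - v^* = \partial (p - p^*) - e$ over $A$ gives
\begin{equation*}
\sum_{x \in A} (v(x) - v^*(x)) \leq \eta |A| ,
\end{equation*}
which forces $A$ to be empty.
The set $\{ v^* - v > \eta \}$ is empty by the symmetric argument.
This proves the first estimate.

Calibration implies that $p$ minimizes $\langle v, \partial q \rangle$ among all flows with $|q| \leq 1$.
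Therefore
\begin{equation*}
\tfrac12 |v^*|_2^2 \geq \langle v, \hat{f} + \partial p^* \rangle - \tfrac12 |v|_2^2
\geq \langle v, \hat{f} + \partial p \rangle - \tfrac12 |v|_2^2
= \tfrac12 | \hat{f} + \partial p |_2^2 - \tfrac12 |e|_2^2 .
\end{equation*}
The second estimate follows from~\eqref{scaled} and $N = |\Omega| / h^2$.
\end{proof}

\subsection{Other models}
The general problem studied in~\cite{Park} is to minimize $F(u) + TV_{\Omega}(u)$ over $X_h$, where $F$ is $\alpha$-strongly convex and $F'$ is $\beta$-Lipschitz.
Let $\kappa = \beta / \alpha$, and denote the minimizer again by $u^*$.

\begin{corollary}
\label{Cor:general}
Let $0 < \epsilon < \| u^0 - u^* \|$.
An approximation of $u^*$ with $L^2$-error at most $\epsilon$ is obtained from $u^0$ in $\lceil \kappa \log (2 \| u^0 - u^* \| / \epsilon) \rceil$ steps.
Each step consists of one evaluation of $F'$ and $O(\log (2 + \kappa |\Omega|^{1/2} / (\beta h \epsilon)))$ iterations of Algorithm~\ref{Alg:ROF}.
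\end{corollary}
\begin{proof}
Map $u$ to the solution of~\eqref{ROF} with $\lambda = \beta$ and $f = u - F'(u)/\beta$.
This forward-backward map fixes $u^*$ and is a contraction with factor $1 - 1/\kappa$.
Evaluate it with error at most $\epsilon / (2\kappa)$ by Theorem~\ref{Thm:ROF}.
After $j$ steps, the error is at most $(1 - 1/\kappa)^j \| u^0 - u^* \| + \epsilon / 2$.
\end{proof}

For the $TV$-$H^{-1}$ model, $\kappa$ grows with $N$, so Corollary~\ref{Cor:general} does not give polylogarithmic depth in that case.

Theorem~\ref{Thm:flow} also solves two combinatorial problems exactly.

\begin{corollary}
\label{Cor:cut}
The following can be computed with $N \polylog N$ work and $\polylog N$ depth, with high probability, on an embedded planar graph with $N$ vertices:
\begin{enumerate}
\item[\rm (i)] a minimizer of the two-phase segmentation energy $c(S) - b(S)$, for polynomially bounded integers $c \geq 0$ and $b$;
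\item[\rm (ii)] a maximum matching, if the graph is bipartite.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $(r, S)$ solve~\eqref{flow}.
Every set $S'$ satisfies $b(S') - c(S') \leq (b - \partial r)(S') \leq (b - \partial r)(S)$, with equality throughout for $S' = S$.
This proves~(i).
For~(ii), take $b = 1$ on one side and $b = -1$ on the other.
Give capacity $1$ to the arcs from the first side to the second, and capacity $0$ to their reverses.
\end{proof}

\section{Conclusion}
\label{Sec:Conclusion}
We constructed a DDM for the discrete ROF model that converges linearly for all data, with near-linear work and polylogarithmic depth per iteration.
The lower-order term responsible for pseudo-linear convergence was removed by measuring stability in $\ell^1$ and by adapting the subdomains to the residual capacities.
The same decomposition gives a parallel algorithm for planar maximum flow with many sources and sinks whose work is optimal up to logarithmic factors.

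Some questions remain open.
As presented, one flow problem takes $O(\log^9 N)$ successive batches of shortest path computations, and a practical method would need far fewer.
Planar duality is used throughout, so three-dimensional images require a different idea.
The same is true of discretizations whose constraint couples the components of $\p$.

\begin{thebibliography}{99}
\bibitem{ABC} V.~Ashvinkumar, A.~Bernstein, N.~Cao, C.~Grunau, B.~Haeupler, Y.~Jiang, D.~Nanongkai, and H.-H.~Su, \emph{Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights}, Proc. ESA, 2024; arXiv:2303.00811.
\bibitem{BBLST} A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak, and T.-W.~Tu, \emph{Combinatorial maximum flow via weighted push-relabel on shortcut graphs}, Proc. FOCS, 2025.
\bibitem{BKMNW} G.~Borradaile, P.~N.~Klein, S.~Mozes, Y.~Nussbaum, and C.~Wulff-Nilsen, \emph{Multiple-source multiple-sink maximum flow in directed planar graphs in near-linear time}, SIAM J. Comput., 46 (2017), pp.~1280--1303.
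\bibitem{CD} A.~Chambolle and J.~Darbon, \emph{On total variation minimization and surface evolution using parametric maximum flows}, Int. J. Comput. Vis., 84 (2009), pp.~288--307.
\bibitem{CTWY} H.~Chang, X.-C.~Tai, L.-L.~Wang, and D.~Yang, \emph{Convergence rate of overlapping domain decomposition methods for the Rudin--Osher--Fatemi model based on a dual formulation}, SIAM J. Imaging Sci., 8 (2015), pp.~564--591.
\bibitem{Cohen} E.~Cohen, \emph{Approximate max-flow on small depth networks}, SIAM J. Comput., 24 (1995), pp.~579--597.
\bibitem{Dong} S.~Dong, Y.~Gao, G.~Goranci, Y.~T.~Lee, R.~Peng, S.~Sachdeva, and G.~Ye, \emph{Nested dissection meets IPMs: Planar min-cost flow in nearly-linear time}, Proc. SODA, 2022.
\bibitem{FHLRS} N.~Fischer, B.~Haeupler, R.~Latypov, A.~Roeyskoe, and A.~L.~Sulser, \emph{A simple parallel algorithm with near-linear work for negative-weight single-source shortest paths}, Proc. SOSA, 2025; arXiv:2410.20959.
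\bibitem{FS} M.~Fornasier and C.-B.~Sch\"onlieb, \emph{Subspace correction methods for total variation and $\ell_1$-minimization}, SIAM J. Numer. Anal., 47 (2009), pp.~3397--3428.
\bibitem{Gale} D.~Gale, \emph{A theorem on flows in networks}, Pacific J. Math., 7 (1957), pp.~1073--1082.
\bibitem{Hassin} R.~Hassin, \emph{Maximum flow in $(s,t)$ planar networks}, Inform. Process. Lett., 13 (1981), p.~107.
\bibitem{HL} M.~Hinterm\"uller and A.~Langer, \emph{Non-overlapping domain decomposition methods for dual total variation based image denoising}, J. Sci. Comput., 62 (2015), pp.~456--481.
\bibitem{Hochbaum} D.~S.~Hochbaum, \emph{An efficient algorithm for image segmentation, Markov random fields and related problems}, J. ACM, 48 (2001), pp.~686--701.
\bibitem{JaJa} J.~J\'aJ\'a, \emph{An Introduction to Parallel Algorithms}, Addison-Wesley, 1992.
\bibitem{KaS} A.~Karczmarz and P.~Sankowski, \emph{A deterministic parallel APSP algorithm and its applications}, Proc. SODA, 2021; arXiv:2101.02311.
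\bibitem{KW} J.~Kivinen and M.~K.~Warmuth, \emph{Exponentiated gradient versus gradient descent for linear predictors}, Inform. and Comput., 132 (1997), pp.~1--63.
\bibitem{KlS} P.~N.~Klein and S.~Subramanian, \emph{A linear-processor polylog-time algorithm for shortest paths in planar graphs}, Proc. FOCS, 1993; Tech. Report CS-93-35, Brown University.
\bibitem{KoS} V.~Kolmogorov and A.~Shioura, \emph{New algorithms for convex cost tension problem with application to computer vision}, Discrete Optim., 6 (2009), pp.~378--393.
\bibitem{LN} C.-O.~Lee and C.~Nam, \emph{Primal domain decomposition methods for the total variation minimization, based on dual decomposition}, SIAM J. Sci. Comput., 39 (2017), pp.~B403--B423.
\bibitem{LPP} C.-O.~Lee, E.-H.~Park, and J.~Park, \emph{A finite element approach for the dual Rudin--Osher--Fatemi model and its nonoverlapping domain decomposition methods}, SIAM J. Sci. Comput., 41 (2019), pp.~B205--B228.
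\bibitem{LP} C.-O.~Lee and J.~Park, \emph{Fast nonoverlapping block Jacobi method for the dual Rudin--Osher--Fatemi model}, SIAM J. Imaging Sci., 12 (2019), pp.~2009--2034.
\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math., 36 (1979), pp.~177--189.
\bibitem{MN} G.~L.~Miller and J.~Naor, \emph{Flow in planar graphs with multiple sources and sinks}, SIAM J. Comput., 24 (1995), pp.~1002--1017.
\bibitem{NJJ} R.~Nishihara, S.~Jegelka, and M.~I.~Jordan, \emph{On the convergence rate of decomposable submodular function minimization}, Proc. NIPS, 2014.
\bibitem{Park} J.~Park, \emph{Pseudo-linear convergence of an additive Schwarz method for dual total variation minimization}, Electron. Trans. Numer. Anal., 54 (2021), pp.~176--197.
\bibitem{ROF} L.~I.~Rudin, S.~Osher, and E.~Fatemi, \emph{Nonlinear total variation based noise removal algorithms}, Phys. D, 60 (1992), pp.~259--268.
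\bibitem{Sankowski} P.~Sankowski, \emph{NC algorithms for weighted planar perfect matching and related problems}, Proc. ICALP, 2018.
\bibitem{Sherman} J.~Sherman, \emph{Nearly maximum flows in nearly linear time}, Proc. FOCS, 2013.
\bibitem{Thorup} M.~Thorup, \emph{Compact oracles for reachability and approximate distances in planar digraphs}, J. ACM, 51 (2004), pp.~993--1024.
\end{thebibliography}

\end{document}
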